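\documentclass[12pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Finite time blow-up by collision of stable standing waves for nonlinear Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonlinear Schr\"odinger equations and systems on $\R^N$ whose energy, at prescribed masses, is unbounded from below but has a local minimizer. Such minimizers give orbitally stable standing waves. We prove that collisions of these waves can create singularities. If the nonlinearity is focusing and mass supercritical at large amplitude, then for every large $K$ there are solutions which converge, as $t\to-\infty$, to a sum of $K$ copies of the wave, without radiation, and which blow up in finite time. This holds in every dimension, for all velocities obeying a separation condition and an upper bound, and no nondegeneracy is required. The result applies to the local minimizers of Gou and Jeanjean and to the scalar equation with mixed powers. For the one-dimensional cubic equation with an additional high power, we show that two stable waves suffice.
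\end{abstract}

\section{Introduction}

This paper deals with the dynamics of the system
\begin{equation}\label{sys}
\begin{cases}
i\pa_t\Psi_1+\Delta\Psi_1+\mu_1|\Psi_1|^{p_1-2}\Psi_1+\beta r_1|\Psi_1|^{r_1-2}\Psi_1|\Psi_2|^{r_2}=0,\\
i\pa_t\Psi_2+\Delta\Psi_2+\mu_2|\Psi_2|^{p_2-2}\Psi_2+\beta r_2|\Psi_1|^{r_1}|\Psi_2|^{r_2-2}\Psi_2=0,
\end{cases}
\end{equation}
where $\mu_i,\beta>0$ and $r_i>1$, and more generally of
\begin{equation}\label{nls}
i\pa_t\Psi+\Delta\Psi+f(\Psi)=0,\qquad \Psi(t):\R^N\to\C^\ell,\qquad f=\n F .
\end{equation}
The associated energy is
\[
J(u):=\frac12\|\n u\|_2^2-\int_{\R^N}F(u)\,dx .
\]
For $a\in(0,\infty)^\ell$ and $\rho>0$ we set
\[
S(a):=\{u\in H^1:\|u_i\|_2^2=a_i\text{ for all }i\},\qquad \B(\rho):=\{u\in H^1:\|\n u\|_2^2<\rho\}.
\]

Gou and Jeanjean \cite{GJ} studied \eqref{sys} in the two ranges
\begin{itemize}
\item[$(H_0)$] $2<p_1,p_2<2+\frac4N<r_1+r_2<2^*$,
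\item[$(H_1)$] $r_1+r_2<2+\frac4N<p_1,p_2<2^*$,
\end{itemize}
in which $J$ is unbounded from below on $S(a)$. They found $\beta_0,\rho_0>0$, depending on $a$, such that for $0<\beta\le\beta_0$
\begin{equation}\label{gj}
m:=\inf_{S(a)\cap\B(\rho_0)}J<0,\qquad J\ge0\ \text{ on }S(a)\cap[\B(2\rho_0)\setminus\B(\rho_0)],
\end{equation}
see \cite[Lemmas 2.5 and 3.1]{GJ}. Under $(H_0)$, and under $(H_1)$ if $N\le4$, the minimizing sequences for $m$ are compact up to translation, and there is a minimizer with positive components. Its Lagrange multipliers are negative if $N\le4$ \cite[Theorems 1.1 and 1.2]{GJ}. By the argument of Cazenave and Lions \cite{CL}, the set of minimizers is orbitally stable whenever the Cauchy problem is well posed \cite[Theorem 1.6]{GJ}. Soave \cite{So} developed the corresponding theory for a single equation with mixed powers.

Thus stable waves coexist with collapse. By Galilean invariance these waves can travel with any velocity, and one would like to know whether they are still protected from collapse when they meet. In attractive condensates they are not: collapse caused by the collision of stable solitary waves has been seen in simulations \cite{Pa} and in experiments \cite{Ng}.

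On the rigorous side, solutions behaving like a sum of solitary waves in one time direction were constructed in \cite{Me,MM,CLC}, and for systems in \cite{IL}. Little is known about them once the waves have met. The collisions which have been described for non-integrable models are perturbative, involving very fast waves \cite{AFS} or one very small wave \cite{MM2,Pe}, and no singularity forms in them. Blow-up with colliding bubbles was obtained for the mass critical Schr\"odinger equation in \cite{MR} and for the mass critical Hartree equation in \cite{SW}. There, however, each bubble is an unstable ground state, which can blow up by itself. We know of no previous proof that a collision of \emph{stable} waves of a Schr\"odinger equation produces a singularity. Our purpose is to show that this is a general phenomenon.

We work under the following assumptions.
\begin{itemize}
\item[$(F_1)$] $F\in C^1(\C^\ell,\R)$ depends only on $|z_1|,\dots,|z_\ell|$, $F(0)=0$, and $|f(z)|\le C(|z|^{q-1}+|z|^{p-1})$ with $2<q\le p<2^*$.
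\item[$(F_2)$] There exist $s>2+\frac4N$ and $c_0,C_0>0$ such that
\[
G(z):=\tfrac N2\,z\cdot f(z)-(N+2)F(z)\ge c_0|z|^s-C_0|z|^2 .
\]
\item[$(W)$] There exist $0<\rho_0<\rho_1$, $\eps_0>0$ and $\vp\in S(a)\cap\B(\rho_0)$ such that, with $m:=J(\vp)$ and for real-valued functions,
\[
J\ge m\text{ on }S(a)\cap\B(\rho_0),\qquad J\ge m+\eps_0\text{ on }S(a)\cap[\B(\rho_1)\setminus\B(\rho_0)].
\]
Moreover $\vp_i>0$ and $-\Delta\vp_i=\lambda_i\vp_i+f_i(\vp)$ with $\lambda_i<0$, for all $i$.
\end{itemize}
A solution of \eqref{nls} on an interval $I$ is understood to belong to $L^\infty_{loc}(I,H^1)\cap W^{1,\infty}_{loc}(I,H^{-1})$. It blows up at $T^*$ if $\|\n\Psi(t)\|_2\to\infty$ as $t\uparrow T^*$. Under the additional condition
\begin{itemize}
\item[$(F_3)$] $|f(z)-f(z')|\le C(1+|z|+|z'|)^{p-2}|z-z'|$,
\end{itemize}
the Cauchy problem is locally well posed in $H^1$, solutions are unique in the above class, and they conserve the energy, see \cite{Ka} and \cite[Chapter 4]{Ca}. For \eqref{sys} this condition means $r_1,r_2\ge2$. We do not need it for our existence statements.

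Let $K\ge2$. We choose velocities $v_j\in\R^N$ and impact parameters $\xi_j\in\R^N$, $1\le j\le K$, with
\begin{equation}\label{conf}
|v_j-v_k|\ge\delta\quad(j\ne k),\qquad |v_j|\le v,\qquad|\xi_j|\le L .
\end{equation}
We set $x_j(t):=v_jt+\xi_j$ and
\[
\cR_\theta(t,x):=\sum_{j=1}^Ke^{i\theta^j}e^{\frac i2v_j\cdot x}\vp(x-x_j(t)),\qquad
D(t):=\inf_\theta\|\Psi(t)-\cR_\theta(t)\|_{H^1},
\]
where $\theta^j\in\R^\ell$ acts componentwise. Our main result is the following.

\begin{thm}\label{thm1}
Assume $(F_1)$, $(F_2)$ and $(W)$, and let $\delta>0$. There exist $C_*,\alpha>0$ such that the following holds for every configuration \eqref{conf} satisfying
\begin{equation}\label{cond}
K^{\frac{s-2}2}\ge C_*\,v^2\,(L+\log K)^{\frac{N(s-2)}2}.
\end{equation}
\begin{itemize}
\item[(i)] There exist $T^*\in[-C_*(L+\log K),0]$ and a solution $\Psi$ of \eqref{nls} on $(-\infty,T^*)$ such that $D(t)\to0$ as $t\to-\infty$ and $\Psi$ blows up at $T^*$.
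\item[(ii)] If $(F_3)$ holds, then every maximal solution with $D(t)=o(|t|^{-\alpha})$ as $t\to-\infty$ blows up at a time in that interval.
\end{itemize}
\end{thm}

Condition \eqref{cond} can be met for every large $K$. Indeed, if the $v_j$ are $K$ points of $\delta\mathbb Z^N$ closest to the origin, then $v^2\le CK^{2/N}$, and $\frac2N<\frac{s-2}2$ is exactly mass supercriticality. The spacing $\delta$ may be as small as we wish, and the phases play no role. In particular (ii) applies to the exponentially convergent multi-solitons of \cite{MM}, whenever the assumptions of that paper also hold.

\begin{cor}\label{cor}
Let $a_1,a_2>0$ and $0<\beta\le\beta_0$, and let $\vp$ be a minimizer for \eqref{gj} with positive components. The conclusions of Theorem \ref{thm1} hold for \eqref{sys} in the following cases:
\begin{itemize}
\item[(a)] $(H_1)$ holds and $N\le4$, with $s=\min\{p_1,p_2\}$;
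\item[(b)] $(H_0)$ holds, $N\ge1$, $p_1=p_2$, $r_1=r_2$, $\mu_1=\mu_2$ and $a_1=a_2$, with $s=r_1+r_2$. In this case (ii) concerns solutions with $\Psi_1=\Psi_2$.
\end{itemize}
For all small masses they also hold for the scalar equation
\begin{equation}\label{mixed}
i\pa_t\Psi+\Delta\Psi+\mu|\Psi|^{q-2}\Psi+\mu'|\Psi|^{p-2}\Psi=0,
\end{equation}
where $N\ge1$, $\mu,\mu'>0$ and $2<q<2+\frac4N<p<2^*$.
\end{cor}

Our second theorem shows that two waves can be enough. It concerns
\begin{equation}\label{1d}
i\pa_t\Psi+\pa_x^2\Psi+|\Psi|^2\Psi+|\Psi|^{p-2}\Psi=0\quad\text{on }\R .
\end{equation}

\begin{thm}\label{thm2}
Let $a>0$ satisfy $2\pi<a^2<4\sqrt3$. There exist $\rho_0,p_0,v_0,c_1,\alpha>0$ such that, for $p\ge p_0$, the set of minimizers of $J$ on $S(a)\cap\B(\rho_0)$ is nonempty, orbitally stable, and contains a positive even function. Let $\vp$ be such a function and let
\[
K=2,\qquad v_1=-v_2=v,\qquad\xi_1=\xi_2=0,\qquad v_0\le v\le e^{c_1p}.
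\]
Then \eqref{1d} has a solution with $D(t)\to0$ as $t\to-\infty$ which blows up at some $T^*\le0$. Every maximal solution with $D(t)=o(|t|^{-\alpha})$ as $t\to-\infty$ also blows up at some $T^*\le0$.
\end{thm}

\begin{remark}
i) For $N=1$, $q=4$ and $\mu'=0$, equation \eqref{mixed} is integrable and its solitons collide elastically. Corollary \ref{cor} shows that any focusing supercritical perturbation, however weak, makes some multi-solitons singular.

ii) Under $(F_3)$ the blow-up is robust. It follows from bounds on $\Psi$ at a single time $t_0$, when the waves are still far apart, and these bounds persist under small perturbations in $H^1\cap L^2(|x|^2dx)$.

iii) If $(F_1)$ holds with $p<2+\frac4N$, the energy controls the $H^1$ norm and there is no blow-up. We leave open the case of mass critical growth. We also leave open $(H_0)$ without symmetry, where $(F_2)$ fails because the coupling vanishes on segregated states.
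\end{remark}

Let us describe the proof. The energy of our solutions is in general positive and far above any mountain pass level, so the variational criteria for blow-up do not apply. We use the virial identity of Glassey \cite{Gl} twice. Without its supercritical term, it forces the whole mass, of order $K$, into a ball of radius $O(L+\log K)$, whatever happens during the collision. H\"older's inequality then makes the supercritical term so large that the variance would become negative. Combining the virial identity with lower bounds in terms of the variance goes back to Lushnikov \cite{Lu}, see also \cite{HPR,DR}.

To run this argument we must follow the $K$ waves from $t=-\infty$ up to a time of order $-(L+\log K)$, with constants independent of $K$. We use the compactness scheme of \cite{Me,MM}, but we do not linearize, since $f$ need not be Lipschitz and $\vp$ may be degenerate. Instead we remove from $\Psi$ a phase whose gradient is constant near each wave and equals $x/2t$ away from them, in the spirit of Graf's vector field \cite{Gr}. The excess energy of the resulting function controls its current, an observation related to \cite{Ba}. The current in turn controls the mass which leaves each wave, and this closes the estimate.

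Section \ref{pre} contains the regularization of \eqref{nls} and the virial inequality. In Section \ref{in} we control the incoming waves. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section \ref{pro1}, and Theorem \ref{thm2} in Section \ref{pro2}. The computation behind Lemma \ref{ident} is given in an appendix.

\begin{notation}
We write $H^1=H^1(\R^N,\C^\ell)$ and $\Sigma=\{u\in H^1:|x|u\in L^2\}$. The dot denotes the real scalar product, and $\n F$ is the corresponding gradient. We set $[u]=(|u_1|,\dots,|u_\ell|)$. For a vector of masses, $|a|=\sum_i|a_i|$. Integrals without a domain are over $\R^N$.
\end{notation}

\section{Preliminary results}\label{pre}

Under $(F_1)$ and $(W)$, elliptic regularity gives $\vp\in C^1\cap H^2$ and $\vp(x)\to0$ at infinity. Since all $\lambda_i<0$, the sum $\sum_i\vp_i$ is a subsolution of $-\Delta+c^2$ outside a ball, for some $c>0$. The comparison principle and Caccioppoli's inequality then give, with a possibly smaller $c$,
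\begin{equation}\label{decay}
\|\vp\|_{H^1(|x|>R)}\le Ce^{-cR}\quad\text{for all }R>0 .
\end{equation}

Fix $\bar p\in(p,2^*)$. Convolve $F$ with a sufficiently concentrated radial mollifier and cut it off near $|z|=1/n$ and $|z|=n$. This gives $F_n\in C_c^\infty(\C^\ell\setminus\{0\})$, satisfying $(F_1)$ with a constant independent of $n$, and such that $f_n=\n F_n$ obeys
\begin{equation}\label{omega}
|F_n(z)-F(z)|+|z|\,|f_n(z)-f(z)|\le\omega_n(|z|^2+|z|^{\bar p}),\qquad\omega_n\to0 .
\end{equation}
We define $J_n$ and $G_n$ accordingly. Since $f_n$ is smooth and globally Lipschitz, the equation
\begin{equation}\label{reg}
i\pa_t\Psi_n+\Delta\Psi_n+f_n(\Psi_n)=0
\end{equation}
is globally well posed in $\Sigma$. Its solutions conserve $J_n$ and the masses, and satisfy the usual local conservation laws \cite{Ca}. In particular
\begin{equation}\label{vir}
\frac{d^2}{dt^2}\|x\Psi_n\|_2^2=16J_n(\Psi_n)-8\int G_n(\Psi_n),\qquad
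\Big|\frac d{dt}\|x\Psi_n\|_2\Big|\le2\|\n\Psi_n\|_2 .
\end{equation}

\begin{lem}\label{limit}
Assume $(F_1)$. Let $\Psi_n$ solve \eqref{reg}, with $\Psi_n(t_0)$ bounded in $\Sigma$. Up to a subsequence, there exist $T^*\in(t_0,\infty]$ and a solution $\Psi$ of \eqref{nls} on $[t_0,T^*)$ such that, on each compact subinterval, $\Psi_n$ is bounded in $\Sigma$ and converges to $\Psi$ uniformly in $L^r$, $2\le r<2^*$. If $T^*<\infty$, then $\Psi$ blows up at $T^*$.
\end{lem}

\begin{proof}
On an interval where $\|\Psi_n\|_{H^1}\le\Lambda+1$, the derivative $\pa_t\Psi_n$ is bounded in $H^{-1}$. By interpolation $\Psi_n$ is H\"older continuous with values in $L^q\cap L^p$, uniformly in $n$. Hence $\int F_n(\Psi_n)$ is uniformly H\"older continuous, and by conservation of energy so is $\|\n\Psi_n\|_2^2$. Therefore there is $\tau(\Lambda)>0$, independent of $n$, such that
\begin{equation}\label{loc}
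\|\Psi_n(t)\|_{H^1}\le\Lambda\quad\Longrightarrow\quad\|\Psi_n\|_{H^1}\le\Lambda+1\text{ on }[t,t+\tau(\Lambda)].
\end{equation}

For large integers $\Lambda$, let $T_n(\Lambda)\le\infty$ be the first time after $t_0$ at which $\|\Psi_n\|_{H^1}=\Lambda$. After a diagonal extraction, $T_n(\Lambda)\to T(\Lambda)$ for each $\Lambda$. We set $T^*=\sup_\Lambda T(\Lambda)$, so that $T^*>t_0$ by \eqref{loc}. On compact subintervals of $[t_0,T^*)$ the sequence is bounded in $H^1$, hence in $\Sigma$ by \eqref{vir}, and it is equicontinuous in $L^2$. Ascoli's theorem gives the convergence, and by \eqref{omega} the limit solves \eqref{nls}.

Suppose that $T^*<\infty$ and that $\|\Psi(t_k)\|_{H^1}$ is bounded for some $t_k\uparrow T^*$. We have
\[
\|\n\Psi_n(t_k)\|_2^2=2J_n(\Psi_n(t_0))+2\int F(\Psi(t_k))+o(1)\quad\text{as }n\to\infty .
\]
So $\limsup_n\|\Psi_n(t_k)\|_{H^1}$ is bounded independently of $k$. Then \eqref{loc} bounds $\Psi_n$ beyond $T^*$, a contradiction.
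\end{proof}

\begin{lem}\label{virial}
In the setting of Lemma \ref{limit}, let
\[
Y_0:=\limsup_n\|(x+2it_0\n)\Psi_n(t_0)\|_2,\qquad Y_1:=\limsup_n\|\n\Psi_n(t_0)\|_2 .
\]
Then, for $t_0\le t<T^*$,
\[
\|x\Psi(t)\|_2^2+8\int_{t_0}^t(t-\tau)\int G(\Psi(\tau))\,dx\,d\tau\le(Y_0+2|t|Y_1)^2-8(t-t_0)^2\int F(\Psi(t_0)).
\]
\end{lem}

\begin{proof}
We integrate \eqref{vir} twice, recalling that $\frac d{dt}\|x\Psi_n\|_2^2=4\sum_i\im\int\bar\Psi_{n,i}\,x\cdot\n\Psi_{n,i}$. This gives
\begin{multline*}
\|x\Psi_n(t)\|_2^2+8\int_{t_0}^t(t-\tau)\int G_n(\Psi_n(\tau))\,dx\,d\tau\\
=\|(x+2it_0\n-2it\n)\Psi_n(t_0)\|_2^2-8(t-t_0)^2\int F_n(\Psi_n(t_0)).
\end{multline*}
We conclude by the triangle inequality, \eqref{omega} and Fatou's lemma.
\end{proof}

\section{The incoming waves}\label{in}

In this section we assume $(F_1)$, $(W)$ and \eqref{conf}, with $\delta\ge\delta_0>0$. The constants $c,C$ depend only on $N,\ell,\delta_0$ and the constants in $(F_1)$, $(W)$ and \eqref{decay}. They do not depend on $K,v,L,\delta$.

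Let $\zeta$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For $t<0$ we define
\begin{gather*}
\Phi(y):=\frac{|y|^2}2-\sum_j\zeta\Big(\frac{|y-v_j|}\delta\Big)\frac{|y-v_j|^2}2,\\
\Theta(t,x):=\frac t2\Phi\Big(\frac xt\Big),\qquad A:=\n\Theta,\qquad R(t):=\frac{\delta|t|}{32}.
\end{gather*}
The terms of the sum have disjoint supports, so
\begin{equation}\label{phi}
|\n\Phi(y)-y|\le C\delta,\qquad|D^2\Phi|\le C,\qquad|D^4\Phi|\le C\delta^{-2}.
\end{equation}
On the ball $|x-v_jt|\le8R(t)$ we have $\Theta=\frac12v_j\cdot x-\frac14|v_j|^2t$ and $A=\frac12v_j$. We only consider times at which $R(t)\ge L+\sqrt N$. Then this ball contains $B(x_j(t),4R(t))$, and $|x_j(t)-x_k(t)|\ge30R(t)$ for $j\ne k$.

Let $d(t,x):=\min_j|x-x_j(t)|$. Fix a smooth $\vartheta:[0,\infty)\to[0,\frac\pi2]$, equal to $0$ on $[0,2]$ and to $\frac\pi2$ on $[3,\infty)$. We put
\[
\chi_{j,R}:=\cos\vartheta\Big(\frac{|x-x_j(t)|}R\Big),\qquad\chi_j:=\chi_{j,R(t)},\qquad\chi_0:=\sin\vartheta\Big(\frac d{R(t)}\Big),
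\]
so that $\sum_{j=0}^K\chi_j^2=1$. Given a solution $\Psi_n$ of \eqref{reg} in $\Sigma$, we set
\begin{gather*}
U:=e^{-i\Theta}\Psi_n,\qquad u:=[U],\qquad P_i:=\im(\bar U_i\n U_i),\\
\nu:=\int_{d\ge2R(t)}|u|^2,\qquad b^j_i:=\int\chi_j^2u_i^2 .
\end{gather*}
Almost everywhere $|\n U_i|^2=|\n u_i|^2+|P_i|^2/u_i^2$, the quotient being $0$ where $u_i=0$. The kinetic energy of the current is
\[
\kappa:=\|\n U\|_2^2-\|\n u\|_2^2=\sum_i\int\frac{|P_i|^2}{u_i^2}.
\]

\begin{lem}\label{transport}
Let $R$ be a constant with $R\le R(t)$ on a time interval. Let $g$ be a Lipschitz function of the form $g_j(x-x_j(t))$ on each $B(x_j(t),3R)$, and equal to a fixed constant elsewhere. Then on that interval
\[
\Big|\frac d{dt}\int g\,u_i^2\Big|\le2\|u_i\n g\|_2\sqrt\kappa,\qquad\Big|\frac d{dt}\|gu\|_2\Big|\le2\|\n g\|_\infty\sqrt\kappa .
\]
\end{lem}

\begin{proof}
The local conservation of mass reads $\pa_tu_i^2+2\dv(P_i+Au_i^2)=0$. Since $\pa_tg+2A\cdot\n g=0$, we get $\frac d{dt}\int gu_i^2=2\int\n g\cdot P_i$. The first bound follows from the Cauchy--Schwarz inequality. The second follows by applying the first to $g^2$.
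\end{proof}

The next estimate is proved in the Appendix.

\begin{lem}\label{ident}
There holds
\[
\Big|\frac d{dt}J_n(U)\Big|\le\frac C{|t|}\int_{d\ge4R(t)}\big(|\n U|^2+\delta^2|U|^2+|U|^q+|U|^p\big).
\]
\end{lem}

We now draw the consequence of $(W)$. Let $\rho_*:=\frac12(\rho_0+\rho_1)$.

\begin{lem}\label{coer}
There exists $c_*>0$ such that, at any time at which
\[
\max_{j\ge1}\|\n(\chi_ju)\|_2^2\le\rho_*,\qquad\|\n(\chi_0u)\|_2\le1,\qquad\nu+\sum_j|b^j-a|\le c_*,
\]
we have, for all $\gamma>0$ and $j\ge0$,
\begin{equation}\label{cube}
\int\chi_j^2(|u|^q+|u|^p)\le\gamma\|\n(\chi_ju)\|_2^2+C_\gamma\|\chi_ju\|_2^2 .
\end{equation}
Moreover, if $k$ is the number of $j\ge1$ with $\|\n(\chi_ju)\|_2^2=\rho_*$, then
\begin{equation}\label{lower}
\frac\kappa2+\frac14\|\n(\chi_0u)\|_2^2+k\eps_0\le J(U)-Km+C\Big(\nu+\sum_j|b^j-a|\Big).
\end{equation}
\end{lem}

\begin{proof}
Each $\chi_ju$, $j\ge0$, is bounded in $H^1$ by $C$. A unit cube $\Omega$ meets the support of at most one $\chi_j$ with $j\ge1$. Hence $\|u\|_{L^r(\Omega)}\le C$ for $r=q,p$. By the H\"older and Sobolev inequalities,
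\[
\int_\Omega\chi_j^2|u|^r\le C\|\chi_ju\|_{L^r(\Omega)}^2\le\frac\gamma2\|\n(\chi_ju)\|_{L^2(\Omega)}^2+C_\gamma\|\chi_ju\|_{L^2(\Omega)}^2 .
\]
Summing over a tiling of $\R^N$ gives \eqref{cube}.

Next, since the $\n\chi_j$ are bounded and supported in $\{d\ge2R(t)\}$,
\[
\|\n u\|_2^2=\sum_{j\ge0}\Big(\|\n(\chi_ju)\|_2^2-\int|\n\chi_j|^2|u|^2\Big)\ge\sum_{j\ge0}\|\n(\chi_ju)\|_2^2-C\nu .
\]
On the support of $\chi_j$, $j\ge1$, we have $1-\chi_j\le\chi_0^2$. Thus $(F_1)$ gives
\[
\Big|F(u)-\sum_{j\ge1}F(\chi_ju)\Big|\le C\chi_0^2(|u|^q+|u|^p).
\]
Using \eqref{cube} with $j=0$ and $\gamma$ small, and $\|\chi_0u\|_2^2\le\nu$, we obtain
\[
J(U)\ge\frac\kappa2+\frac14\|\n(\chi_0u)\|_2^2+\sum_{j\ge1}J(\chi_ju)-C\nu .
\]

Finally, multiply the $i$-th component of $\chi_ju$ by $(a_i/b_i^j)^{1/2}$. This produces an element of $S(a)$ at distance at most $C|b^j-a|$ from $\chi_ju$ in $H^1$. If $c_*$ is small, it lies in $\B(\rho_1)$, and it lies outside $\B(\rho_0)$ when $\|\n(\chi_ju)\|_2^2=\rho_*$. As $J$ is Lipschitz on bounded sets, $(W)$ yields \eqref{lower}.
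\end{proof}

We compare $U$ with the truncated sum $Z_\theta(t):=\sum_{j\ge1}e^{i\theta^j}\chi_j\,\vp(\cdot-x_j(t))$.

\begin{prop}\label{key}
There exist $\alpha\ge4$ and, for each small $\eps_*>0$, a constant $C_1$, all independent of $K,v,L,\delta$, with the following property. Define $t_0<0$ and $\eps(t)$ by
\[
R(t_0)=L+C_1\log(K(1+\delta)),\qquad\eps(t):=\eps_*(t_0/t)^\alpha .
\]
There is $\eta>0$, independent of $T$ and $n$, such that if $T\le\min\{t_0,-1/\eta\}$ and
\begin{equation}\label{init}
\omega_n+\|U(T)-Z_\theta(T)\|_{H^1}\le\eta\,\eps(T)\quad\text{for some }\theta,
\end{equation}
then on $[T,t_0]$
\begin{gather}
\max_{j\ge1}\|\n(\chi_ju)\|_2^2\le\rho_*,\qquad\kappa+\|\n(\chi_0u)\|_2^2\le\eps(t),\label{boot}\\
\delta^2\nu+\sum_j|b^j-a|\le\eps(t),\qquad J_n(U)\le Km+\eps(t),\label{out1}\\
\|U\|_{H^1}^2+\|U\|_q^q+\|U\|_p^p\le CK.\label{out2}
\end{gather}
In addition
\begin{equation}\label{out3}
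\|(x+2it_0\n)\Psi_n(t_0)\|_2\le\sqrt K\big(\|x\vp\|_2+L\sqrt{|a|}+C|t_0|\big).
\end{equation}
\end{prop}

\begin{proof}
The constants are chosen in the order $\alpha,\eps_*,C_1,\eta$, and $C$ never depends on them. We write $C'$ for constants which may depend on everything except $T,n,\eta$.

The function $R^\alpha e^{-cR}$ decreases for $R\ge\alpha/c$. Hence, for $C_1$ large,
\begin{equation}\label{gauge}
K(1+\delta)^2e^{-cR(t)}\le\alpha^{-2}\eps(t)\quad\text{for all }t\le t_0 .
\end{equation}
We also have
\begin{equation}\label{int}
\int_{-\infty}^t\frac{\eps(\tau)}{|\tau|}\,d\tau=\frac{\eps(t)}\alpha,\qquad\int_{-\infty}^t\sqrt{\eps(\tau)}\,d\tau\le\frac{4|t|}\alpha\sqrt{\eps(t)} .
\end{equation}
Suppose that \eqref{boot} holds on some interval $[T,t_1]\subset[T,t_0]$. We shall show that it then holds there with strict inequalities.

\medskip\noindent{\it Step 1: the masses.} Fix $t\in[T,t_1]$ and freeze the radius $R=R(t)$ on $[T,t]$. Let $w:=\min\{1,(d/R-1)_+\}$. By \eqref{decay} and \eqref{init},
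\[
\|wu(T)\|_2\le C\sqrt Ke^{-cR}+\eta\eps(T).
\]
Since $|t|/R=32/\delta$, Lemma \ref{transport} and \eqref{boot}, \eqref{gauge}, \eqref{int} give, for $\eta$ small,
\[
\sup_{[T,t]}\|wu\|_2\le\frac C{\alpha\delta}\sqrt{\eps(t)} .
\]
As $w=1$ on $\{d\ge2R\}$, this bounds $\nu(t)$.

Next fix $i$ and take $g=\sum_j\pm\chi_{j,R}^2$, the signs being those of $b_i^j(t)-a_i$. Then $|\n g|\le Cw/R$, and Lemma \ref{transport} gives
\[
\sum_j|b_i^j(t)-a_i|\le CKe^{-cR}+C'\eta\eps(T)+\frac CR\sup_{[T,t]}\|wu\|_2\int_T^t\sqrt\kappa\,d\tau .
\]
Altogether, for $\eta$ small,
\begin{equation}\label{step1}
\delta^2\nu+\sum_j|b^j-a|\le C\alpha^{-2}\eps(t)\quad\text{on }[T,t_1].
\end{equation}
For $\eps_*$ small, Lemma \ref{coer} therefore applies on $[T,t_1]$. Summing \eqref{cube} over $j$, and using $\|\n U\|_2^2\le\kappa+\sum_{j\ge0}\|\n(\chi_ju)\|_2^2$, we obtain \eqref{out2} on that interval.

\medskip\noindent{\it Step 2: the energy.} On $\{d\ge4R(t)\}$ we have $\chi_0=1$. So Lemma \ref{ident}, \eqref{boot}, \eqref{cube} and \eqref{step1} give $|\frac d{dt}J_n(U)|\le C\eps(t)/|t|$. At time $T$, by \eqref{omega} and \eqref{init},
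\[
|J_n(U(T))-Km|\le C'\big(e^{-cR(T)}+\eta\eps(T)\big)\le\eps(T)/\alpha
\]
if $\eta$ is small, because $T\le-1/\eta$. Moreover $|J(U)-J_n(U)|\le C'\omega_n\le\eps(T)/\alpha$ by \eqref{out2}. With \eqref{int} this gives
\begin{equation}\label{step2}
\max\{J(U),J_n(U)\}\le Km+C\alpha^{-1}\eps(t)\quad\text{on }[T,t_1].
\end{equation}

\medskip\noindent{\it Step 3: closing the estimate.} Inserting \eqref{step1} and \eqref{step2} in \eqref{lower}, we find
\[
\tfrac12\kappa+\tfrac14\|\n(\chi_0u)\|_2^2+k\eps_0\le C\alpha^{-1}\eps(t).
\]
For $\alpha$ large and $\eps_*\le\eps_0$, this gives $k=0$ and $\kappa+\|\n(\chi_0u)\|_2^2\le\frac12\eps(t)$. Thus \eqref{boot} is strict.

At $t=T$, the bounds \eqref{step1} and \eqref{step2} follow from \eqref{init} alone. So do the gradient conditions of Lemma \ref{coer}, because $|\n(\chi_ju)|\le|\n(\chi_jU)|$. The same computation therefore proves \eqref{boot} strictly at $T$. By continuity, \eqref{boot} holds on all of $[T,t_0]$, and \eqref{out1}, \eqref{out2} follow.

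\medskip\noindent{\it Step 4: proof of \eqref{out3}.} We have
\[
(x+2it\n)\Psi_n=e^{i\Theta}\big((x-2tA)U+2it\n U\big).
\]
The vector $x-2tA$ equals $x-v_jt$ on $B(x_j(t),4R(t))$, and by \eqref{phi} it is everywhere $O(R(t))$. Let $R_0=R(t_0)$ and $w:=\min\{d,2R_0\}$. At time $t_0$,
\[
|x-2t_0A|\le w+L+CR_0\mathbf 1_{\{d\ge2R_0\}} .
\]
By Lemma \ref{transport} and \eqref{int}, for $\eta$ small,
\[
\|wu(t_0)\|_2\le\sqrt K\|x\vp\|_2+2R_0\eta\eps(T)+C|t_0|\le\sqrt K\|x\vp\|_2+C|t_0| .
\]
Also $R_0\sqrt{\nu(t_0)}\le R_0/\delta\le|t_0|$ and $\|u\|_2\le\sqrt{K|a|}+\eta\eps(T)$. Together with \eqref{out2}, this proves \eqref{out3}.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Corollary \ref{cor}}\label{pro1}

We first construct the incoming solution. This does not use $(F_2)$. Let
\[
E:=\sum_j\Big(m+\frac{|a|}8|v_j|^2\Big)=\lim_{t\to-\infty}J(\cR_\theta(t)),
\]
the limit being uniform in $\theta$. Note that $v\ge\delta/2$, so that $|E|\le CKv^2$.

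\begin{lem}\label{exist}
In the setting of Proposition \ref{key}, there exist $T_n\to-\infty$ and solutions $\Psi_n$ of \eqref{reg} which satisfy \eqref{boot}--\eqref{out2} on $[T_n,t_0]$, as well as \eqref{out3} and
\begin{equation}\label{grad}
\|\n\Psi_n\|_2^2\le CKv^2\quad\text{on }[T_n,t_0].
\end{equation}
A subsequence converges in $L^2$, locally uniformly on $(-\infty,t_0]$, to a solution $\Psi$ of \eqref{nls} with $\|\Psi\|_2^2=K|a|$ and $D(t)\to0$ as $t\to-\infty$.
\end{lem}

\begin{proof}
For $n$ large, choose $T_n\to-\infty$ so slowly that $\omega_n\le\eta\eps(T_n)$, and prescribe $U(T_n)=Z_0(T_n)$. Then Proposition \ref{key} applies. Moreover $J_n(\Psi_n)\to E$ and $\|\Psi_n\|_2^2\to K|a|$. Conservation of energy and \eqref{out2} give \eqref{grad}.

By \eqref{out3}, \eqref{grad} and \eqref{vir}, the sequence is bounded in $\Sigma$ on compact subintervals of $(-\infty,t_0]$. As in Lemma \ref{limit}, a subsequence converges to a solution $\Psi$. From now on $U=e^{-i\Theta}\Psi$. By weak lower semicontinuity, $U$ and $\Psi$ are bounded in $H^1$ on $(-\infty,t_0]$, and
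\begin{equation}\label{lsc}
J(U(t))\le Km+\eps(t),\qquad J(\Psi(t))\le E .
\end{equation}

Let $g\in C_c^\infty(\R^N)$. For $|t|$ large, apply Lemma \ref{transport} to $g(x-x_j(\cdot))$ on $[T_n,t]$ and let $n\to\infty$. We obtain
\[
\Big|\int g(x-x_j(t))|U_i(t)|^2-\int g\vp_i^2\Big|\le C(g,K)\,|t|\sqrt{\eps(t)},
\]
and the right-hand side tends to $0$ as $t\to-\infty$, since $\alpha\ge4$.

Now take any $t_k\to-\infty$. Up to a subsequence, $U(t_k,\cdot+x_j(t_k))\rightharpoonup\psi^j$ in $H^1$ for each $j$, and the last estimate shows that $[\psi^j]=\vp$. These profiles carry the whole mass $K|a|$. Hence
\[
U(t_k)-\sum_j\psi^j(\cdot-x_j(t_k))\to0
\]
in $L^2$, and thus in $L^q\cap L^p$. Consequently $\int F(U(t_k))\to K\int F(\vp)$, and \eqref{lsc} gives
\[
\sum_j\|\n\psi^j\|_2^2\le\liminf_k\|\n U(t_k)\|_2^2\le K\|\n\vp\|_2^2 .
\]
But $|\n\psi_i^j|^2=|\n\vp_i|^2+\vp_i^2|\n(\psi_i^j/\vp_i)|^2$ and $\vp_i>0$. So each $\psi_i^j/\vp_i$ is a constant of modulus one.

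On $B(x_j(t),4R(t))$ the function $\Theta-\frac12v_j\cdot x$ does not depend on $x$. Hence there are phases $\theta_k$ such that $e_k:=\Psi(t_k)-\cR_{\theta_k}(t_k)\to0$ in $L^2$. Since $e_k$ is bounded in $H^1$ and $\vp\in H^2$,
\[
E\ge J(\Psi(t_k))=J(\cR_{\theta_k}(t_k))+\tfrac12\|\n e_k\|_2^2+o(1)=E+\tfrac12\|\n e_k\|_2^2+o(1).
\]
Thus $e_k\to0$ in $H^1$. As the sequence $t_k$ was arbitrary, $D(t)\to0$.
\end{proof}

\begin{lem}\label{fast}
Let $\Psi$ solve \eqref{nls} near $t=-\infty$, with $D(t)=o(|t|^{-\alpha})$. Then $\Psi(t)\in\Sigma$ for $|t|$ large, and
\[
\inf_\theta\|e^{-i\Theta}\Psi(t)-Z_\theta(t)\|_{H^1}=o(|t|^{-\alpha}).
\]
\end{lem}

\begin{proof}
Let $\Omega(t):=\{|x|>(v+1)|t|\}$. By \eqref{decay}, $\|\Psi(t)\|_{H^1(\Omega(t))}=o(|t|^{-\alpha})$. Set $w_k:=\min\{k,(|x|-(v+1)|t|)_+\}$. The local conservation of mass gives
\[
\frac d{dt}\|w_k\Psi\|_2\le(v+3)\|\Psi\|_{H^1(\Omega(t))},
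\]
and $\|w_k\Psi(t)\|_2\to0$ as $t\to-\infty$. Integrating and letting $k\to\infty$, we get
\[
\|(|x|-(v+1)|t|)_+\Psi(t)\|_2=o(|t|^{1-\alpha}).
\]
In particular $\Psi(t)\in\Sigma$.

By \eqref{phi}, $|A|\le C(\delta+|x|/|t|)$. So $A$ is bounded on $\{|x|\le(v+2)|t|\}$, and outside this ball the $L^2$ norms of $A\Psi$ and $A\cR_\theta$ are $o(|t|^{-\alpha})$. Therefore $\|e^{-i\Theta}(\Psi-\cR_\theta)\|_{H^1}=o(|t|^{-\alpha})$ for the optimal $\theta$. Finally, by \eqref{decay}, $e^{-i\Theta}\cR_\theta$ is exponentially close in $H^1$ to some $Z_{\theta'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(i)]
We take $\delta_0=\delta$ and fix $\eps_*$. The constants may now depend on these and on $(F_2)$. Put $\Lambda:=L+\log K$, so that $c\Lambda\le|t_0|\le C\Lambda$.

Let $\Psi_n$ and $\Psi$ be given by Lemma \ref{exist}. Lemma \ref{limit} extends $\Psi$ to $(-\infty,T^*)$ with $T^*>t_0$, and $\Psi$ blows up at $T^*$ if $T^*<\infty$. It remains to prove that $T^*\le0$. Assume by contradiction that $T^*>0$.

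By \eqref{out3}, \eqref{grad} and \eqref{out2},
\[
Y_0\le C\sqrt K\Lambda,\qquad Y_1\le C\sqrt Kv,\qquad\int|F(\Psi(t_0))|\le CK .
\]
Thus Lemma \ref{virial} and $(F_2)$ give, for $t_0\le t\le0$,
\begin{equation}\label{main}
\|x\Psi(t)\|_2^2+8c_0\int_{t_0}^t(t-\tau)\|\Psi(\tau)\|_s^s\,d\tau\le CK(\Lambda^2+v^2t^2).
\end{equation}
Let $\tau_0:=\delta|t_0|/(2v)$. Then $\tau_0\le|t_0|$ and $c\Lambda\le v\tau_0\le C\Lambda$.

For $t\in[-\tau_0,0]$, inequality \eqref{main} shows that $\|x\Psi(t)\|_2^2\le CK\Lambda^2$. Hence half of the mass $K|a|$ lies in a ball of radius $C\Lambda$. By H\"older's inequality,
\[
\|\Psi(t)\|_s^s\ge cK^{\frac s2}\Lambda^{-\frac{N(s-2)}2}\quad\text{for }t\in[-\tau_0,0].
\]
We insert this in \eqref{main} at $t=0$ and find
\[
\frac{\Lambda^2}{v^2}K^{\frac s2}\Lambda^{-\frac{N(s-2)}2}\le CK\Lambda^2 .
\]
This contradicts \eqref{cond} if $C_*$ is large.
\end{proof}

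\begin{proof}[Proof of Theorem \ref{thm1}(ii)]
Since $D(t)\to0$, the solution $\Psi$ has mass $K|a|$ and energy $E$. By Lemma \ref{fast} we can fix $T$ so negative that the solutions $\Psi_n$ of \eqref{reg} with $\Psi_n(T)=\Psi(T)$ satisfy \eqref{init} for $n$ large. Proposition \ref{key} applies, and \eqref{grad} holds on $[T,t_0]$ because $J_n(\Psi_n)\to E$. The proof of (i) then shows that a subsequence converges to a solution on $[T,T^*)$ which blows up at some $T^*\in(t_0,0]$. By uniqueness this solution is $\Psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a), $F(z)=\sum_i\frac{\mu_i}{p_i}|z_i|^{p_i}+\beta|z_1|^{r_1}|z_2|^{r_2}$ satisfies $(F_1)$ with $q=r_1+r_2$ and $p=\max p_i$. A term of $F$ which is homogeneous of degree $r$ appears in $G$ multiplied by $\frac N2(r-2)-2$. This factor is positive for $r=p_1,p_2$, and $2<r_1+r_2<\min p_i$. Hence $(F_2)$ holds with $s=\min p_i$. Condition $(W)$, with $\rho_1=2\rho_0$ and $\eps_0=-m$, follows from the results of \cite{GJ} recalled in the Introduction.

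In case (b), let $\bar J$ be the scalar energy associated with $\bar F(z)=\frac{\mu_1}{p_1}|z|^{p_1}+\frac\beta2|z|^{2r_1}$. Then
\begin{equation}\label{sync}
J(u_1,u_2)=\bar J(u_1)+\bar J(u_2)+\frac\beta2\int\big(|u_1|^{r_1}-|u_2|^{r_1}\big)^2 .
\end{equation}
If $(u_1,u_2)\in S(a)\cap\B(\rho_0)$, then $(u_i,u_i)\in S(a)\cap\B(2\rho_0)$, and \eqref{gj} gives $2\bar J(u_i)\ge m$. By \eqref{sync}, a positive minimizer thus has $\vp_1=\vp_2$. Its two multipliers are then equal, and they are negative because at least one of them is \cite[Lemma 2.7]{GJ}.

So $\bar F$ and $\vp_1$ satisfy $(W)$ with the radii $\rho_0/2$ and $\rho_0$, and $\bar F$ satisfies $(F_1)$ and $(F_2)$ with $s=2r_1$. We apply Theorem \ref{thm1} to the scalar equation. If $\Psi$ solves it, then $(\Psi,\Psi)$ solves \eqref{sys}.

Finally, \eqref{mixed} is this scalar equation, with $p_1=q$, $2r_1=p$, $\mu_1=\mu$ and $\beta r_1=\mu'$. The condition $\beta\le\beta_0$ holds for small masses, since $\beta_0\to\infty$ as $a_1,a_2\to0$ \cite[Lemma 3.1]{GJ}.
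\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{pro2}

Here $N=\ell=1$ and $F(z)=\frac14|z|^4+\frac1p|z|^p$, with $p\ge12$. Let $J_0$ be the energy of the cubic equation and let
\[
Q(x):=\frac a{\sqrt8}\operatorname{sech}\frac{ax}4 .
\]
This is the only positive even minimizer of $J_0$ on $S(a)$. It satisfies
\[
\|Q'\|_2^2=\frac{a^3}{48},\qquad J_0(Q)=-\frac{a^3}{96},\qquad\|xQ\|_2^2=\frac{4\pi^2}{3a}.
\]
Since $a^4<48$, we can fix $a^3/48<\rho_0<\rho_1<1/a$.

\begin{lem}\label{well}
For $p$ large, the minimizing sequences of $J$ on $S(a)\cap\B(\rho_0)$ are compact up to translation, and there is a positive even minimizer. Any such minimizer $\vp$ satisfies $(W)$ and \eqref{decay} with constants independent of $p$. Moreover $\|x\vp\|_2\to\|xQ\|_2$ as $p\to\infty$.
\end{lem}

\begin{proof}
On $S(a)\cap\B(\rho_1)$ we have $\|u\|_\infty^2\le\|u\|_2\|u'\|_2\le\sqrt{a\rho_1}<1$. So $J\to J_0$ uniformly on this set as $p\to\infty$. The sharp Gagliardo--Nirenberg inequality $\|u\|_4^4\le3^{-1/2}\|u\|_2^3\|u'\|_2$ gives, on $S(a)$,
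\[
J_0(u)\ge\frac12\big(\|u'\|_2-\|Q'\|_2\big)^2-\frac{a^3}{96}.
\]
Also $m:=\inf_{S(a)\cap\B(\rho_0)}J\le J(Q)\le-a^3/96$. The inequalities in $(W)$ follow, with $\eps_0$ independent of $p$.

If $u\in\B(\rho_1)$ has mass $b\in(0,a)$, then $u(bx/a)\in S(a)\cap\B(\rho_1)$, and the energy of this function is less than $\frac abJ(u)$. Hence
\begin{equation}\label{sub}
J(u)>\frac bam .
\end{equation}
Let $u_k$ be a minimizing sequence. It does not vanish, since $m<0$. So after translation and extraction, $u_k\rightharpoonup u\ne0$. If $b=\|u\|_2^2<a$, the Brezis--Lieb lemma and \eqref{sub} give
\[
m=J(u)+\lim_kJ(u_k-u)>\frac bam+\frac{a-b}am,
\]
which is impossible. Thus $b=a$. Then $J(u)=m$, $u\in\B(\rho_0)$, and $u_k\to u$ in $H^1$.

The minimizer $\vp=|u|$ solves $-\vp''=\lambda\vp+\vp^3+\vp^{p-1}$. So it is positive and, after a translation, even and decreasing in $|x|$. Testing with $\vp$, we find
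\[
2a\ge-\lambda a\ge4\int F(\vp)-\|\vp'\|_2^2\ge-4m\ge\frac{a^3}{24}.
\]
Since $\vp(x)^2\le a/(2|x|)$, it follows that $\vp''\ge\frac{a^2}{48}\vp$ for $|x|\ge48/a$. The first integral of the equation gives $(\vp')^2\le-\lambda\vp^2$. Hence \eqref{decay} holds uniformly in $p$. As $p\to\infty$, $\vp$ is a minimizing sequence for $J_0$, so $\vp\to Q$. The uniform decay gives $\|x\vp\|_2\to\|xQ\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The stability of the set of minimizers follows from Lemma \ref{well} and \cite{CL}. In what follows all constants are independent of $p$ and $v$.

\medskip\noindent{\it Step 1: before the collision.} The truncated nonlinearity
\[
\tilde f(z):=|z|^2z\big(1+\min\{|z|,1\}^{p-4}\big)
\]
agrees with $f$ for $|z|\le1$. It satisfies $(F_1)$ with both exponents equal to $4$, uniformly in $p$, and its energy equals $J$ on $S(a)\cap\B(\rho_1)$. We apply Proposition \ref{key} and Lemma \ref{exist} to $\tilde f$, with $K=2$, $L=0$ and $\delta=2v\ge\delta_0=1$. For $v$ large,
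\[
c\,\frac{\log v}v\le|t_0|\le C\,\frac{\log v}v .
\]
By \eqref{boot} and \eqref{out1}, if $\eps_*$ is fixed small enough,
\[
\|\Psi_n\|_\infty^2\le\|\chi_0u\|_\infty^2+\max_{j=1,2}\|\chi_ju\|_\infty^2\le C\eps_*+\sqrt{(a+\eps_*)\rho_*}\le1 .
\]
So the limit $\Psi$ solves \eqref{1d} on $(-\infty,t_0]$, with $D(t)\to0$. By \eqref{out3} and \eqref{grad},
\begin{equation}\label{data}
\|(x+2it_0\pa_x)\Psi(t_0)\|_2\le\sqrt2\|x\vp\|_2+C\frac{\log v}v,\qquad\|\pa_x\Psi(t_0)\|_2\le Cv .
\end{equation}

Now let $\Psi$ be any solution of \eqref{1d} with $D(t)=o(|t|^{-\alpha})$. By Lemma \ref{fast} we may start the regularized truncated flows from $\Psi(T)$, with $T$ very negative. Their limit is again bounded by $1$, so it equals $\Psi$ by uniqueness. Thus $\Psi$ exists up to $t_0$ and satisfies \eqref{data}. It remains to show that \eqref{data} forces blow-up.

\medskip\noindent{\it Step 2: the collision.} Assume that $\Psi$ exists beyond $t=0$. For $p\ge12$,
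\[
G(z)=\Big(\frac12-\frac3p\Big)|z|^p-\frac14|z|^4\ge\frac18|z|^p-\frac12|z|^2 .
\]
We apply Lemma \ref{virial} to $f$, with $\Psi_n(t_0)=\Psi(t_0)$. Since $F\ge0$ and $\|\Psi\|_2^2=2a$, we get, for $t_0\le t\le0$,
\[
\|x\Psi(t)\|_2^2+\int_{t_0}^t(t-\tau)\|\Psi(\tau)\|_p^p\,d\tau\le\Big(\sqrt2\|x\vp\|_2+C\frac{\log v}v+Cv|t|\Big)^2+4at_0^2 .
\]
The condition $a^2>2\pi$ says that $2\|xQ\|_2^2<(2a)^3/12$. We can therefore fix $V$ and $h>1$ with
\[
2\|xQ\|_2^2<V<\frac{(2a)^3}{12h^2}.
\]
By Lemma \ref{well}, there exist $\gamma,p_0,v_0>0$ such that, for $p\ge p_0$ and $v\ge v_0$, we have $\gamma/v\le|t_0|$ and
\begin{equation}\label{two}
\|x\Psi(t)\|_2^2+\int_{t_0}^t(t-\tau)\|\Psi(\tau)\|_p^p\,d\tau\le V\quad\text{for }t\in[-\gamma/v,0].
\end{equation}

A function $\varrho$ with $0\le\varrho\le h$ and $\int\varrho=M$ satisfies $\int x^2\varrho\ge M^3/(12h^2)$, the extremal case being $h$ times the indicator function of a centered interval. We apply this to $\varrho=\min\{|\Psi(t)|^2,h\}$. By \eqref{two}, for $t\in[-\gamma/v,0]$,
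\[
\int(|\Psi(t)|^2-h)_+\ge e_0:=2a-(12h^2V)^{1/3}>0,
\]
and hence $\|\Psi(t)\|_p^p\ge e_0h^{\frac p2-1}$. Then \eqref{two} at $t=0$ gives
\[
\frac{\gamma^2}{2v^2}\,e_0h^{\frac p2-1}\le V .
\]
After increasing $p_0$, this is false for $v\le h^{p/8}$. The theorem follows with $c_1=\frac18\log h$.
\end{proof}

\begin{remark}
If $\Psi$ solves \eqref{1d}, then $(\Psi,\Psi)$ solves \eqref{sys} with $N=1$, $\mu_i=1$, $p_i=p$, $r_i=2$ and $\beta=\frac12$. These exponents satisfy $(H_1)$. The analogue of \eqref{sync} shows that $(\vp,\vp)$ minimizes the energy of the system among pairs with both components in $S(a)\cap\B(\rho_0)$. With Lemma \ref{well}, it also shows that the minimizing sequences are compact up to translation. Thus Theorem \ref{thm2} provides a singular collision of two stable waves for \eqref{sys} as well.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{ident}]
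Let $\varrho:=|U|^2$, $P:=\sum_iP_i$ and $\Pi:=\sum_i\im(\bar\Psi_{n,i}\n\Psi_{n,i})=P+A\varrho$. Denote by $M$ the symmetric matrix $DA=\frac1{2t}D^2\Phi(x/t)$. We have
\[
J_n(U)=J_n(\Psi_n)+\int\Big(\frac12|A|^2\varrho-A\cdot\Pi\Big),
\]
and the first term on the right is constant. The field $A$ grows linearly in $x$ and $\Psi_n\in C(\R,\Sigma)$. So the local conservation of mass and momentum gives
\begin{align*}
\frac d{dt}\int\frac12|A|^2\varrho&=\int(A\cdot\pa_tA)\varrho+2\int MA\cdot\Pi,\\
\frac d{dt}\int A\cdot\Pi&=\int\pa_tA\cdot\Pi+2\int\sum_{k,l}M_{kl}\,\pa_k\Psi_n\cdot\pa_l\Psi_n\\
&\quad-\frac12\int(\Delta\dv A)\varrho-\int(\dv A)\big(U\cdot f_n(U)-2F_n(U)\big).
\end{align*}
Since $\pa_k\Psi_n=e^{i\Theta}(\pa_kU+iA_kU)$,
\[
\sum_{k,l}M_{kl}\,\pa_k\Psi_n\cdot\pa_l\Psi_n=\sum_{k,l}M_{kl}\,\pa_kU\cdot\pa_lU+2MA\cdot P+(MA\cdot A)\varrho .
\]
When we subtract, the terms $(A\cdot\pa_tA)\varrho$ and $(MA\cdot A)\varrho$ cancel, and we are left with
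\begin{align*}
\frac d{dt}J_n(U)&=-\int(\pa_tA+2MA)\cdot P-2\int\sum_{k,l}M_{kl}\,\pa_kU\cdot\pa_lU\\
&\quad+\frac12\int(\Delta\dv A)\varrho+\int(\dv A)\big(U\cdot f_n(U)-2F_n(U)\big).
\end{align*}
With $y=x/t$ we compute
\[
\pa_tA+2MA=\frac1{2t}D^2\Phi(y)\big(\n\Phi(y)-y\big).
\]
This is the point where the size of the velocities disappears. Indeed, by \eqref{phi},
\[
|\pa_tA+2MA|\le\frac{C\delta}{|t|},\qquad|M|\le\frac C{|t|},\qquad|\Delta\dv A|\le\frac C{|t|R(t)^2}.
\]
All these coefficients vanish on the balls $B(x_j(t),4R(t))$. The lemma now follows from $\delta|P|\le|\n U|^2+\delta^2|U|^2$, from $(F_1)$ for $F_n$, and from $R(t)\ge1$ and $\delta\ge\delta_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFS} W. K. Abou Salem, J. Fr\"ohlich, I. M. Sigal, Colliding solitons for the nonlinear Schr\"odinger equation, Comm. Math. Phys. 291 (2009).
\bibitem{Ba} V. Banica, Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).
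\bibitem{Ca} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CL} T. Cazenave, P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982).
\bibitem{CLC} R. C\^ote, S. Le Coz, High-speed excited multi-solitons in nonlinear Schr\"odinger equations, J. Math. Pures Appl. 96 (2011).
\bibitem{DR} T. Duyckaerts, S. Roudenko, Going beyond the threshold: scattering and blow-up in the focusing NLS equation, Comm. Math. Phys. 334 (2015).
\bibitem{Gl} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, J. Math. Phys. 18 (1977).
\bibitem{GJ} T. Gou, L. Jeanjean, Multiple positive normalized solutions for nonlinear Schr\"odinger systems, Nonlinearity 31 (2018), arXiv:1705.09612.
\bibitem{Gr} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).
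\bibitem{HPR} J. Holmer, R. Platte, S. Roudenko, Blow-up criteria for the 3D cubic nonlinear Schr\"odinger equation, Nonlinearity 23 (2010).
\bibitem{IL} I. Ianni, S. Le Coz, Multi-speed solitary wave solutions for nonlinear Schr\"odinger systems, J. Lond. Math. Soc. 89 (2014).
\bibitem{Ka} T. Kato, On nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 46 (1987).
\bibitem{Lu} P. M. Lushnikov, Dynamic criterion for collapse, JETP Lett. 62 (1995).
\bibitem{MM} Y. Martel, F. Merle, Multi solitary waves for nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).
\bibitem{MM2} Y. Martel, F. Merle, Description of two soliton collision for the quartic gKdV equation, Ann. of Math. 174 (2011).
\bibitem{MR} Y. Martel, P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
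\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990).
\bibitem{Ng} J. H. V. Nguyen, P. Dyke, D. Luo, B. A. Malomed, R. G. Hulet, Collisions of matter-wave solitons, Nature Physics 10 (2014).
\bibitem{Pa} N. G. Parker, A. M. Martin, S. L. Cornish, C. S. Adams, Collisions of bright solitary matter waves, J. Phys. B 41 (2008), arXiv:0712.3002.
\bibitem{Pe} G. Perelman, Two soliton collision for nonlinear Schr\"odinger equations in dimension 1, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
\bibitem{SW} T. Schmid, Y. Wu, On soliton clusters and collision blow up for the $L^2$-critical Hartree equation, arXiv:2606.30640.
\bibitem{So} N. Soave, Normalized ground states for the NLS equation with combined nonlinearities, J. Differential Equations 269 (2020), arXiv:1811.00826.
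\end{thebibliography}

\end{document}
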